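\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[T1]{fontenc}
\usepackage[british]{babel}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}

\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\HH}{H}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Or}{O}
\DeclareMathOperator{\SO}{SO}

\newcommand{\OO}{\mathcal{O}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Pui}{\mathbf{R}}
\newcommand{\eps}{\varepsilon}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{question}[lemma]{Question}

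\title[Real intersections of two quadrics]
{Retract rationality of real intersections of two quadrics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14E08 (primary), 11E12, 14C25, 14P25 (secondary)}

\begin{document}

\begin{abstract}
We show that a smooth intersection of two real quadrics of positive even dimension is retract rational if and only if its real locus is non-empty and connected. The same holds for its varieties of non-maximal linear subspaces. This criterion is false over the real closed field of Puiseux series, already in dimension six. Our main tool is valid over any infinite field of characteristic not two: for these varieties, a decomposition of the diagonal implies retract rationality.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

Let $X$ be a smooth projective variety over a field $k$ which becomes rational over an algebraic closure. One would like to know how much of this survives over $k$. There are three standard ways to ask.
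\begin{enumerate}
\item\label{Q1} Is $X$ rational over $k$?
\item\label{Q2} Is $X$ \emph{retract rational}, i.e.~does the inclusion of some dense open subset of $X$ factor through an open subset of an affine space?
\item\label{Q3} Is $X$ \emph{universally $\CH_0$-trivial}, i.e.~is $\deg:\CH_0(X_L)\to\ZZ$ an isomorphism for all field extensions $k\subset L$?
\end{enumerate}
Each property implies the next. When $k=\RR$, each forces $X(\RR)$ to be non-empty and connected, and the basic problem is to decide when this topological condition suffices.

This paper concerns smooth complete intersections of two quadrics $X\subset\PP^n$ with $n\geq4$. A line on $X$ defined over $k$ makes $X$ rational \cite[Prop.~2.2]{CTSSD87}. For $n=5$ the converse holds, by work of Hassett and Tschinkel \cite{HT21} and of Benoist and Wittenberg \cite{BW23}. There are therefore irrational real threefolds of this kind with connected real locus. The picture in even dimension is different. For $n=4$, Comessatti's theorem \cite{Com12} says that $X$ is rational once $X(\RR)$ is non-empty and connected. Hassett, Koll\'ar and Tschinkel \cite{HKT22} proved the same for $n=6$, by a case analysis of the isotopy classes. Their work leaves open whether connectedness suffices in all even dimensions. To our knowledge, this has not been decided for any of the three properties above.

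The same problem arises for the variety $F_r(X)$ of $r$-planes contained in $X$, which is geometrically rational when $0\leq r\leq n/2-2$. Ji and Suzuki \cite{JS24} obtained a rationality criterion over $\RR$ in the extreme case where $n$ is even and $r=n/2-2$.

\subsection{Statement of results}
We answer Questions \eqref{Q2} and \eqref{Q3} over $\RR$ in every even dimension.

\begin{theorem}\label{thm:real}
Let $n\geq4$ be even and let $X\subset\PP^n_\RR$ be a smooth complete intersection of two quadrics. Then $X$ is retract rational if and only if $X(\RR)$ is non-empty and connected.

More generally, for $0\leq r\leq n/2-2$, the variety $F_r(X)$ is retract rational if and only if its real locus is non-empty and connected.
\end{theorem}

The proof uses the Weierstrass approximation theorem at one point. Some input of this kind is unavoidable, as the theorem does not extend to other real closed fields. Let $\Pui=\bigcup_N\RR((\eps^{1/N}))$ be the field of real Puiseux series.

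\begin{theorem}\label{thm:Puiseux}
Let $n\geq5$ and suppose that $n-2$ is not a power of $2$. Then there is a smooth complete intersection of two quadrics $X\subset\PP^n_\Pui$ such that $X(\Pui)$ is non-empty and semi-algebraically connected, but $X$ is not universally $\CH_0$-trivial. In particular $X$ is not retract rational.
\end{theorem}

The first examples of this type, among them threefolds in $\PP^5$, are due to Colliot-Th\'el\`ene, Pirutka and Scavia \cite{CTPS25}, and we follow their method. What matters here is that $n$ may be even, the first case being $n=8$. That algebraic cycles can behave differently over $\RR$ and over $\Pui$ was observed by Benoist and Wittenberg \cite{BW20} for the real integral Hodge conjecture.

The approximation argument yields only a statement about zero-cycles. We pass from this to a parametrisation by means of the next result. Given an $r$-plane $\Lambda_0\subset X$, hyperbolic reduction of the pencil of quadrics along $\Lambda_0$ produces a quadric bundle $Y\to\PP^1$ of relative dimension $n-2r-3$ (see \S\ref{sec:marked}).

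\begin{theorem}\label{thm:criterion}
Let $k$ be an infinite field of characteristic not $2$ and let $X\subset\PP^n_k$ be a smooth complete intersection of two quadrics. Let $F=F_r(X)$, where $0\leq r\leq n/2-2$. The following are equivalent.
\begin{enumerate}
\item[(a)] $F$ is retract rational.
\item[(b)] $F$ is universally $\CH_0$-trivial.
\item[(c)] $F(k)\neq\emptyset$, and the quadric bundle $Y$ attached to a point of $F(k)$ is universally $\CH_0$-trivial.
\end{enumerate}
\end{theorem}

No parity condition is imposed on $n$ here. For $n=4$ the closest earlier result is the theorem of Tschinkel and Zhang \cite{TZ26} that a universal torsor over a quartic del Pezzo surface is rational once it has a rational point. Universal torsors give no information on $X$ when $n\geq5$, since the geometric Picard group is then generated by the hyperplane class.

We instead view the points of $F$ as lattices in a fixed quadratic space over $k(t)$. This is in the spirit of the description of $F$ by bundles on hyperelliptic curves, due to Desale and Ramanan \cite{DR76} and Ramanan \cite{Ram81}. To such a lattice we attach its spinor genus, in the sense of Eichler \cite{Eic52}. The group of spinor genera is the Chow group $A_0(Y)$ of zero-cycles of degree zero, as computed by Colliot-Th\'el\`ene and Skorobogatov \cite{CTS93}. The key step is Theorem~\ref{thm:lifting}, which shows that a point with trivial spinor genus lifts from a residue field to a local ring. Retract rationality is a lifting property of exactly this kind, as Saltman \cite{Sal84} observed. As a by-product, we find that $F$ is unirational whenever it has a rational point (Lemma \ref{lem:unirational}). This was known for $r=0$ \cite[Prop.~2.3]{CTSSD87}, and for $r=1$ or $k=\RR$ \cite{JS24}.

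\subsection{An application}\label{sec:application}
The contrast between Theorems \ref{thm:real} and \ref{thm:Puiseux} can be seen over $\RR$ alone. For a real number $\eps$, define $X_\eps\subset\PP^8$ by
\begin{align*}
x_1^2+x_2^2+x_3^2+x_4^2+\eps(y_1^2+2y_2^2)&=z^2-2w^2,\\
\eps(x_1^2+2x_2^2+3x_3^2+4x_4^2)+y_0^2+y_1^2+y_2^2&=z^2-w^2.
\end{align*}
For small $\eps>0$ this is smooth, contains no real line, and has real locus $S^4\times S^2$. By a \emph{retraction of complexity at most $d$} we mean a pair of rational maps $X_\eps\dashrightarrow\PP^N\dashrightarrow X_\eps$, with $N\leq d$ and given by forms of degree at most $d$, whose composition is defined and equal to the identity.

\begin{corollary}\label{cor:unbounded}
The variety $X_\eps$ is retract rational for all sufficiently small $\eps>0$. The least complexity of a retraction tends to infinity as $\eps\to0^+$.
\end{corollary}

Thus no finite list of constructions of bounded degree can prove Theorem \ref{thm:real}, even for a single isotopy class of sixfolds.

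\subsection{Questions}
We do not settle Question \eqref{Q1} over $\RR$, and our method does not give stable rationality.

\begin{question}
Is $X_\eps$ rational, or at least stably rational, for small real $\eps>0$?
\end{question}

By Corollary \ref{cor:unbounded}, a positive answer requires parametrisations of unbounded complexity. A negative answer cannot come from unramified cohomology or from a decomposition of the diagonal.

\subsection*{Outline of the paper}
In \S\ref{sec:bundles} we set up the dictionary between linear spaces and lattices, and relate spinor genera to zero-cycles. The lifting theorem and Theorem \ref{thm:criterion} are proved in \S\ref{sec:lifting}. We work over $\RR$ in \S\ref{sec:real}, where we prove Theorem \ref{thm:real}. Finally \S\ref{sec:Puiseux} contains the proofs of Theorem~\ref{thm:Puiseux} and Corollary \ref{cor:unbounded}.

\subsection*{Notation}
\subsubsection*{Algebra}
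The bilinear form of a quadratic form $q$ is $b(x,y)=q(x+y)-q(x)-q(y)$. The reflection in a vector $w$ is $\tau_w(x)=x-b(x,w)w/q(w)$. A \emph{hyperbolic pair} is a pair of isotropic vectors $e,f$ with $b(e,f)=1$. A \emph{value} of $q$ always means a non-zero value. We use the classical theorems of Witt, Springer, Pfister and Knebusch as they appear in \cite{Lam05}.

\subsubsection*{Geometry}
We write $A_0$ for the kernel of the degree map on $\CH_0$. Let $V$ be a smooth projective geometrically integral variety over $k$. If $V$ is retract rational then it is universally $\CH_0$-trivial. If $V$ has a rational point $x$, then it is universally $\CH_0$-trivial if and only if its generic point is rationally equivalent to $x$ on $V_{k(V)}$. For these two facts, see \cite[\S1]{CTP16}.

\section{Quadratic bundles on the projective line}\label{sec:bundles}
Here we identify $F$ with a moduli space of quadratic bundles and define the spinor genus of a point. In this section and the next, $k$, $X$ and $F$ are as in Theorem \ref{thm:criterion}. We put
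\[
m=r+1,\qquad \rho=n+1-2m\geq3.
\]
The variety $F$ is smooth, projective and geometrically integral (see Kuznetsov's appendix to \cite{CT24}).

\subsection{Marked bundles}\label{sec:marked}
Write $X\subset\PP(V)$. The pencil defining $X$ is a quadratic form $q$ on $\VV=V\otimes\OO_{\PP^1}$ with values in $\OO(1)$. As $X$ is smooth, the degeneracy locus $Z\subset\PP^1$ is \'etale of degree $n+1$. Moreover each singular quadric has corank one, and its vertex does not lie on $X$ \cite[Prop.~2.1]{Rei72}.

For a vector bundle $E$ with an $\OO(1)$-valued quadratic form, put $E^\sharp=E^\vee(1)$. The form $b$ gives a map $E\to E^\sharp$. Suppose that this is injective, with cokernel killed by the ideal of $Z$. Then $b$ extends to a pairing on $E^\sharp$ with values in $\OO(1)(Z)$. It induces a pairing on $E^\sharp/E$ with values in $\OO(1)(Z)/\OO(1)$. This applies in particular to
\[
\DD=\VV^\sharp/\VV.
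\]

\begin{definition}
Let $A$ be a noetherian $k$-algebra. A \emph{marked bundle} over $A$ consists of
\begin{itemize}
\item a vector bundle $E$ of rank $\rho$ on $\PP^1_A$,
\item an $\OO(1)$-valued quadratic form on $E$ for which $E\to E^\sharp$ is injective,
\item an isomorphism $E^\sharp/E\cong\DD_A$ which respects the pairings.
\end{itemize}
It is \emph{balanced} if $\HH^0(\PP^1_L,E_L(-1))=0$ for every homomorphism from $A$ to a field $L$.
\end{definition}

Marked bundles are stable under base change, since $\DD_A$ is flat over $A$. Being balanced is an open condition on $\Spec A$. As $\DD$ has length $n+1$, a marked bundle has degree $-m$ on each fibre.

Let $\Lambda\in F(A)$. We regard $\Lambda$ as a direct summand of $V_A$ of rank $m$, and also as an isotropic subbundle of $\VV_A$. It contains no vertex, so $\VV_A\to\Lambda^\sharp$ is surjective. The \emph{hyperbolic reduction}
\[
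E_\Lambda=\Lambda^\perp/\Lambda
\]
is therefore a quadratic bundle of rank $\rho$ (see \cite[\S2]{KS18}). Locally $\VV_A$ is the orthogonal sum of $E_\Lambda$ and a hyperbolic module. If $N\subset V_A^\vee$ denotes the annihilator of $\Lambda$, then
\begin{equation}\label{eqn:dual}
E_\Lambda^\vee=(N\otimes\OO)/b(\Lambda(-1)),
\end{equation}
and the inclusion $N\otimes\OO\subset\VV_A^\vee$ induces a marking of $E_\Lambda$. (The invariance of $\DD$ and its pairing under hyperbolic reduction is studied in \cite{Kuz24}.) The bundle $E_\Lambda$ is balanced, as $\HH^0(\Lambda^\perp(-1))$ and $\HH^1(\Lambda(-1))$ vanish on every fibre.

\begin{lemma}\label{lem:moduli}
Every balanced marked bundle over $A$ is isomorphic to $E_\Lambda$ for a unique $\Lambda\in F(A)$.
\end{lemma}
\begin{proof}
Let $E$ be a balanced marked bundle. We have exact sequences
\begin{align*}
0&\to\VV_A(-1)\to\VV_A^\vee\to\DD_A(-1)\to0,\\
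0&\to E(-1)\to E^\vee\to\DD_A(-1)\to0.
\end{align*}
The first identifies $\HH^0(\DD_A(-1))$ with $V_A^\vee$. On each fibre, $E$ is a sum of line bundles of non-positive degree. Hence $E^\vee$ is globally generated with $\HH^1(E^\vee)=0$, and the second sequence gives
\[
0\to\HH^0(E^\vee)\to V_A^\vee\to\HH^1(E(-1))\to0.
\]
The last term is projective of rank $m$. So $N=\HH^0(E^\vee)$ is the annihilator of a direct summand $\Lambda\subset V_A$ of rank $m$. By \eqref{eqn:dual} and a comparison of ranks, this construction recovers $\Lambda$ from $E_\Lambda$. This proves uniqueness.

The bundle $N\otimes\OO$ carries two bilinear forms with values in $\OO(-1)(Z)$. One comes from its inclusion in $\VV_A^\vee$, and the other from the surjection $j:N\otimes\OO\to E^\vee$. The marking respects the pairings, so their difference takes values in $\OO(-1)$. This has no non-zero global section, so the two forms agree.

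It follows that $\ker j$ is orthogonal to $N\otimes\OO$ inside $\VV_A^\vee$. Away from $Z$, the orthogonal complement of $N\otimes\OO$ is $b(\Lambda(-1))$. Both have rank $m$, so
\[
b(\Lambda(-1))=\ker j\subset N\otimes\OO
\]
away from $Z$. Thus $b(\Lambda,\Lambda)=0$, that is $\Lambda\in F(A)$. Now $b(\Lambda(-1))$ and $\ker j$ are subbundles which agree outside a Cartier divisor, so they agree everywhere. By \eqref{eqn:dual} we obtain an isomorphism $E_\Lambda^\vee\cong E^\vee$, which respects the forms and the markings by construction.
\end{proof}

Until the end of \S\ref{sec:rational_equivalence} we fix a point $\Lambda_0\in F(k)$ and put $E_0=E_{\Lambda_0}$. We denote by
\[
\pi:Y\to\PP^1
\]
the bundle of isotropic lines in $E_0$. The variety $Y$ is smooth because $Z$ is \'etale. Its singular fibres are cones with a rational vertex.

\subsection{Local lattices}
Let $k\subset L$ be a field extension. Put $K=L(t)$ and let $W=W_L$ be the generic fibre of $(E_0)_L$. For a closed point $P\in\PP^1_L$, let $\OO_P$ be the completed local ring, with fraction field $K_P$, valuation $v_P$ and uniformiser $\varpi$. Put $W_P=W\otimes K_P$ and $E_{0,P}=E_0\otimes\OO_P$, and trivialise $\OO(1)$ over $\OO_P$. The valuation of the spinor norm gives a homomorphism
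\[
\sigma_P:\Or(W_P)\to\ZZ/2,\qquad \tau_w\mapsto v_P(q(w)).
\]
Let $G_P\subset\Or(W_P)$ be the open subgroup which preserves $E_{0,P}$ and its marking.

A \emph{unit reflection} of a quadratic module $M$ is a reflection $\tau_u$ with $u\in M$ and $q(u)$ a unit. It preserves $M$ and acts trivially on $M^\sharp/M$. For $e$ isotropic and $u$ orthogonal to $e$, we also have the Eichler transformation
\[
T(e,u):x\mapsto x+b(x,e)u-b(x,u)e-q(u)b(x,e)e.
\]
It has determinant one, and it lies in $G_P$ when $e,u\in E_{0,P}$.

\begin{lemma}\label{lem:local}
Let $P$ be a closed point of $\PP^1_L$.
\begin{enumerate}
\item The group $G_P$ is generated by unit reflections. In particular $\sigma_P(G_P)=0$.
\item For all $\Lambda\in F(L)$, there is an isometry $E_{0,P}\cong E_\Lambda\otimes\OO_P$ respecting the markings.
\item We have $\sigma_P\neq0$ if and only if the fibre $Y_P$ has a rational point.
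\item If $W_P$ is anisotropic, then $\ker\sigma_P=G_P$.
\item Let $e,f\in E_{0,P}$ be a hyperbolic pair. Let $\Omega$ be the group generated by the $T(e,u)$ and $T(f,u)$, for $u\in W_P$ orthogonal to $e$ and $f$. Then $\ker\sigma_P=\Omega\, G_P$.
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose that $u,u'$ lie in a quadratic $\OO_P$-module and that $q(u)=q(u')$ is a unit. Then one of $q(u'-u)$ and $q(u'+u)$ is a unit, and accordingly $\tau_{u'-u}$ or $\tau_u\tau_{u'+u}$ sends $u'$ to $u$. By induction on an orthogonal basis, any isometry between unimodular submodules extends to a product of unit reflections. Applying this to hyperbolic submodules of $\VV\otimes\OO_P$ with Lagrangians $\Lambda_0$ and $\Lambda$ gives (2).

Choose an orthogonal basis $e_1,\ldots,e_\rho$ of $E_{0,P}$. We may assume that each $q(e_i)$ is a unit, except that $v_P(q(e_\rho))=1$ when $P\in Z_L$. Up to unit reflections, an element of $G_P$ fixes all basis vectors of unit length. It is then trivial, since for $P\in Z_L$ the reflection $\tau_{e_\rho}$ acts by $-1$ on the marking. This proves (1).

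A primitive vector $w\in E_{0,P}$ is of one of three types.
\begin{itemize}
\item The value $q(w)$ is a unit.
\item The reduction of $w$ spans the radical. Then $v_P(q(w))=1$, and $\tau_w$ preserves $E_{0,P}$ and acts by $-1$ on the marking.
\item The reduction of $w$ is a smooth point of $Y_P$. By Hensel's lemma, it lifts to the first vector of a hyperbolic pair $e,f\in E_{0,P}$. Here $v_P(q(e+\varpi f))=1$.
\end{itemize}
The group $\Or(W_P)$ is generated by reflections, and the third type occurs if and only if $W_P$ is isotropic. Parts (3) and (4) follow.

For (5) we use Eichler's theorem that, as $\rho\geq3$, the group $\Omega$ is the kernel of the spinor norm on $\SO(W_P)$ (see \cite{Eic52} or \cite[\S6.4]{HO89}). Let $g\in\ker\sigma_P$. Multiplying on the right by $\tau_{e+f}$ if necessary, we may assume that $\det g=1$. The spinor norm of $g$ is represented by a unit $a$, and then $g\tau_{e+f}\tau_{e+af}\in\Omega$.
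\end{proof}

\subsection{The spinor genus}
For anisotropic $w\in W$, the value $q(w)$ is a rational section of $\OO(1)$. So $\dv q(w)$ is a divisor of degree one on $\PP^1_L$. We define
\[
C(L)=\Bigl(\bigoplus_{P:\,\sigma_P\neq0}(\ZZ/2)\cdot P\Bigr)\Big/\bigl\langle\,\dv q(w)\bmod2\ :\ w\in W,\ q(w)\neq0\,\bigr\rangle.
\]
If $W$ is isotropic then every divisor of degree one has the form $\dv q(w)$, so $C(L)=0$.

Given $g_P\in\Or(W_P)$ for all $P$, almost all in $G_P$, the marked lattices $g_PE_{0,P}$ are the completions of a marked bundle with generic fibre $W$. By Witt cancellation over $K$ and Lemma~\ref{lem:local}(2), each $E_\Lambda$ with $\Lambda\in F(L)$ is isomorphic to a bundle of this form. We put
\[
c(\Lambda)=\sum_P\sigma_P(g_P)\,P\ \in C(L).
\]
The $g_P$ are unique up to right multiplication by $G_P$ and simultaneous left multiplication by $\Or(W)$. Hence $c(\Lambda)$ is well-defined. If we replace the base point by $\Lambda_1\in F(L)$, then $C(L)$ is unchanged and $c$ becomes $c-c(\Lambda_1)$.

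\begin{lemma}\label{lem:surjective}
The map $c:F(L)\to C(L)$ is surjective.
\end{lemma}
\begin{proof}
We may assume that $W$ is anisotropic. Choose $g_P$ representing a given element of $C(L)$, and let $E$ be the associated marked bundle. For $w\in\HH^0(E(-1))$ we have $q(w)\in\HH^0(\OO(-1))=0$, so $w=0$. Thus $E$ is balanced and Lemma \ref{lem:moduli} applies.
\end{proof}

\subsection{Zero-cycles on the quadric bundle}
The following is a form of the main computation of \cite{CTS93}. We recall the argument, as our normalisation is different.

\begin{lemma}\label{lem:CTS}
The map $z\mapsto\pi_*z\bmod2$ defines a homomorphism $\theta:\CH_0(Y_L)\to C(L)$, which restricts to an isomorphism $A_0(Y_L)\cong C(L)$.
\end{lemma}
\begin{proof}
Every fibre has a zero-cycle of degree two. By Springer's theorem, a fibre with a zero-cycle of odd degree has a rational point. So by Lemma \ref{lem:local}(3), the divisors $\pi_*z$ are exactly those with even multiplicity at each $P$ for which $\sigma_P=0$.

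Let $\mathcal N\subset K^*$ be the group generated by norms from finite extensions over which $W$ is isotropic. The cycles rationally equivalent to zero on $Y_L$ push forward onto $\dv\mathcal N$. By Knebusch's norm principle, each element of $\mathcal N$ is a product of ratios $q(w)/q(w')$. Conversely such a ratio lies in $\mathcal N$. This is clear if $W$ is isotropic, and otherwise the ratio is a norm from the quadratic extension which splits a plane containing $w$ and $w'$.

Hence $\theta$ is well-defined. It is surjective on $A_0(Y_L)$, since we may correct the degree of a divisor by a multiple of $\dv q(w)$. For injectivity, let $z$ have degree zero and suppose that $\theta(z)=0$. The group generated by the $\dv q(w)$ contains all doubles of divisors, as $q(hw)=h^2q(w)$. So it contains $\pi_*z$, and on taking degrees we find that $\pi_*z\in\dv\mathcal N$. Changing $z$ by a rational equivalence, we may assume that $\pi_*z=0$. Then $z$ is a sum of cycles of degree zero on fibres. These are rationally equivalent to zero: for cones one uses the lines through the vertex, and for smooth quadrics of positive dimension this is the theorem of Swan and Karpenko \cite[\S71]{EKM08}.
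\end{proof}

\section{Lifting rational points}\label{sec:lifting}
We now show that points with trivial spinor genus can be lifted, and deduce Theorem \ref{thm:criterion}.

\subsection{The lifting theorem}
A lattice with trivial spinor genus is obtained from $E_0$ by Eichler transformations at finitely many points. It may be impossible to lift these points one at a time while keeping the form isotropic along them. We get around this by placing them all in a divisor $q(w)=0$, which lifts because $w$ does.

\begin{theorem}\label{thm:lifting}
Let $A$ be a noetherian semi-local $k$-algebra with residue fields $L_1,\ldots,L_s$. For each $i$, let $\Lambda_i\in F(L_i)$ satisfy $c(\Lambda_i)=0$. Then there exists $\Lambda\in F(A)$ which specialises to each $\Lambda_i$, and such that $c(\Lambda_L)=0$ for every homomorphism from $A$ to a field $L$.
\end{theorem}
\begin{proof}
Describe $E_{\Lambda_i}$ by elements $g_P$, for $P\in\PP^1_{L_i}$. Since $c(\Lambda_i)=0$, after multiplying by reflections of $W_{L_i}$ we may assume that $\sigma_P(g_P)=0$ for all $P$. Let $\Sigma_i$ be the finite set of $P$ with $g_P\notin G_P$. By Lemma \ref{lem:local}(4), the space $W_P$ is isotropic for $P\in\Sigma_i$, so $Y_P$ has a smooth rational point.

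For $d$ large, choose $w_i\in\HH^0(\PP^1_{L_i},E_0(d))$ whose value at each $P\in\Sigma_i$ represents such a point, and whose value at one further point is anisotropic. Lift the $w_i$ to a section $w$ of $E_0(d)$ over $\PP^1_A$. As $k$ is infinite, we may choose the coordinate $t$ so that no $q(w_i)$ vanishes at infinity. Then
\[
\delta=q(w)\in A[t]
\]
has invertible leading coefficient. Let $B$ be the $\delta$-adic completion of $A[t]$, and let $\Sigma'$ be the disjoint union over $i$ of the zero sets of the $q(w_i)$. This contains each $\Sigma_i$. The map
\begin{equation}\label{eqn:B}
B\to\prod_{P\in\Sigma'}\OO_P
\end{equation}
is surjective. Since $B/\delta B$ is finite over $A$, an element of $B$ is a unit if and only if its image is.

Let $\Gamma$ be the group of isometries of $E_0\otimes B[1/\delta]$ generated by $\tau_w$ and the unit reflections of $E_0\otimes B$. Let $\Gamma_0\subset\Gamma$ be the normal subgroup generated by these unit reflections. For $\gamma\in\Gamma$ and $P\in\Sigma'$, we write $\gamma_P\in\Or(W_P)$ for the image of $\gamma$. We claim that for each $P\in\Sigma_i$ there is an element $\gamma\in\Gamma_0$ with
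\begin{equation}\label{eqn:claim}
\gamma_P\in g_PG_P,\qquad \gamma_{P'}=1\quad\text{for all }P'\in\Sigma'\setminus\{P\}.
\end{equation}

By Hensel's lemma there is an isotropic $f\in E_{0,P}$ with $b(w,f)=1$. Put $e=w-\delta f$, so that $e,f$ is a hyperbolic pair. Using \eqref{eqn:B}, choose a vector $u_0\in E_0\otimes B$ of unit length with image $e+f$ at $P$, and put $\lambda=\tau_{u_0}\tau_w\in\Gamma$. We have $\tau_w(e)=-\delta f$ and $\tau_w(f)=-e/\delta$. Hence
\[
\lambda_P(e)=\delta e,\qquad\lambda_P(f)=\delta^{-1}f,
\]
and $\lambda_P$ fixes every $u\in W_P$ orthogonal to $e$ and $f$. For such $u$ and any $j\geq0$ we obtain
\[
T(e,u)=\lambda_P^{-j}\,T(e,\delta^ju)\,\lambda_P^{j},\qquad
T(f,u)=\lambda_P^{j}\,T(f,\delta^ju)\,\lambda_P^{-j}.
\]
As $v_P(\delta)>0$, the middle factors lie in $G_P$ for large $j$. By Lemma \ref{lem:local}(1), each is a product of an even number of unit reflections. Lift the vectors of these reflections to $E_0\otimes B$, so that at each $P'\neq P$ they all have the same image, of unit length. The resulting product lies in $\Gamma_0$ and is trivial at every $P'\neq P$. The same is true of its conjugates by $\lambda^{\pm j}$. Thus $T(e,u)$ and $T(f,u)$ are induced by elements of $\Gamma_0$ which are trivial at all other points, and \eqref{eqn:claim} follows from Lemma \ref{lem:local}(5).

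Let $\gamma\in\Gamma_0$ be the product of the elements \eqref{eqn:claim} over all $i$ and all $P\in\Sigma_i$. By formal gluing \cite[Tag 05ES]{Stacks}, there is a quadratic bundle $E$ on $\PP^1_A$ which equals $E_0$ away from $\delta=0$ and whose completion along $\delta=0$ is $\gamma(E_0\otimes B)$. Reflections in vectors of invertible length act trivially on $\DD\otimes B[1/\delta]$. So the marking transported by $\gamma$ glues to that of $E_0$, and $E$ is a marked bundle.

By construction $E_{L_i}\cong E_{\Lambda_i}$. Thus $E$ is balanced at the closed points of $\Spec A$, hence everywhere. Lemma \ref{lem:moduli} now provides $\Lambda\in F(A)$ specialising to the $\Lambda_i$. Finally, let $A\to L$ be a homomorphism to a field. The bundle $E_L$ is described by the images of $\gamma$ at the zeros $P$ of $\delta$ in $\PP^1_L$. Each $\sigma_P$ vanishes on the image of $\Gamma_0$, so $c(\Lambda_L)=0$.
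\end{proof}

\begin{lemma}\label{lem:unirational}
Let $k\subset L$ be a field extension and let $\Lambda\in F(L)$. Then there is an open subset $U\subset\Aff^N_L$ and a dominant morphism $h:U\to F_L$ such that $\Lambda\in h(U(L))$ and $c$ is constant on $h(U(L))$.
\end{lemma}
\begin{proof}
We may take $L$ as the ground field and $\Lambda$ as the base point. By Tsen's theorem, $W$ is isotropic over $L'(t)$ for some finite extension $L\subset L'$. Hence $C(M)=0$, where $M=L'(F)$. Choose a non-generic point of some $\Aff^N_L$ with residue field $M$, and a rational point outside its closure. Let $A$ be the semi-local ring of $\Aff^N_L$ at these two points. Apply Theorem \ref{thm:lifting} to the generic point of $F$, viewed in $F(M)$, and to $\Lambda\in F(L)$. The resulting morphism $\Spec A\to F_L$ is dominant and extends to an open subset $U$.

It remains to see that $c$ vanishes on $h(U(L))$, after shrinking $U$ around the two points. In the proof of Theorem \ref{thm:lifting}, the bundle $E$ depends only on $w$ and on finitely many vectors of unit length, taken modulo a sufficiently high power of $\delta$. These data extend over a smaller affine $U$, and the last step of that proof then applies to every point of $U$.
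\end{proof}

\subsection{Compatibility with rational equivalence}\label{sec:rational_equivalence}

\begin{lemma}\label{lem:correspondence}
For every field extension $k\subset L$, there is a homomorphism $\CH_0(F_L)\to C(L)$ which sends the class of each $\Lambda\in F(L)$ to $c(\Lambda)$. In particular $A_0(F_L)$ surjects onto $C(L)$.
\end{lemma}
\begin{proof}
Let $M=k(F)$ and let $\eta\in F(M)$ be the generic point. Describe $E_\eta$ by elements $g_1,\ldots,g_s$ at points $P_1,\ldots,P_s$ of $\PP^1_M$, and by the identity elsewhere. As $G_{P_i}$ is open, we may take each $g_i$ to be a product of reflections in vectors of $W_M$. For each $i$ with $\sigma_{P_i}(g_i)=1$, choose a rational point of $Y_{P_i}$. The sum of the closures of these points is a correspondence $\Xi$ on $F\times Y$.

We now spread out over a dense open subset $F^\circ\subset F$. Since $\PP^1$ is proper, we may arrange the following.
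\begin{itemize}
\item The closures $\mathcal P_i\subset\PP^1\times F^\circ$ of the $P_i$ are disjoint, finite and flat over $F^\circ$. Each component of $\Xi$ maps isomorphically onto the corresponding $\mathcal P_i$.
\item The universal marked bundle equals $E_0$ away from the $\mathcal P_i$, and equals $g_iE_0$ near $\mathcal P_i$.
\item Near $\mathcal P_i$, each vector occurring in $g_i$ is regular away from $\mathcal P_i$, and its length is a unit times a power of an equation for $\mathcal P_i$.
\end{itemize}
For $\Lambda\in F^\circ(L)$, both $c(\Lambda)$ and $\theta(\Xi_*[\Lambda])$ are then represented by the fibre of $\sum_i\sigma_{P_i}(g_i)\mathcal P_i$ over $\Lambda$.

Now let $\Lambda\in F(L)$ be arbitrary. As $L$ is infinite, Lemma \ref{lem:unirational} gives a point $\Lambda'\in F^\circ(L)$ which is joined to $\Lambda$ by a rational curve and satisfies $c(\Lambda')=c(\Lambda)$. Therefore
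\[
\theta(\Xi_*[\Lambda])=\theta(\Xi_*[\Lambda'])=c(\Lambda')=c(\Lambda).
\]
The last assertion follows from Lemma \ref{lem:surjective} and the equality $c(\Lambda_0)=0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:criterion}}
We have already recalled that (a) implies (b).

Assume (b). Then $X$ contains an $r$-plane over an extension of odd degree. By the theorems of Amer and Springer, it contains one over $k$ (see \cite[\S2.1]{CT24}). Lemma~\ref{lem:correspondence} shows that $C(L)=0$ for all $L$, so $A_0(Y_L)=0$ by Lemma \ref{lem:CTS}. Moreover $Y$ has a zero-cycle of degree one, lying over any divisor $\dv q(w)$. This proves (c).

Assume (c), so that $C(k(F))=0$ by Lemma \ref{lem:CTS}. Embed a dense affine open subset of $F$ as a closed subscheme of some $\Aff^N$, and let $A$ be the local ring of $\Aff^N$ at its generic point. By Theorem \ref{thm:lifting}, the generic point of $F$ lifts to $F(A)$. The lift extends to a morphism from an open subset of $\Aff^N$ to $F$, which restricts to the identity on a dense open subset of $F$. This proves (a). \qed

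\section{Quadric bundles over the real numbers}\label{sec:real}
In this section $k=\RR$ and $n$ is even, so that $\rho$ is odd. We shall use the following two facts.
\begin{enumerate}
\item[(A)] Let $V$ be a smooth projective geometrically integral real variety whose real locus has $s\geq1$ components. Then $A_0(V)/2\cong(\ZZ/2)^{s-1}$ \cite{CTI81}.
\item[(B)] Let $K=\RR(t_1,\ldots,t_d)$, and let $I$ be the fundamental ideal of its Witt ring. An element of $I^{d+1}$ is zero if its signature vanishes on a dense open subset of $\RR^d$.
\end{enumerate}
For (B), such an element is torsion by the Artin--Lang theorem and Pfister's local-global principle. On the other hand $I^{d+1}$ is torsion-free, because $K(\sqrt{-1})$ is a $C_d$ field \cite[\S35]{EKM08}.

\subsection{Straightening the pencil}\label{sec:straightening}
Fix $\Lambda_0\in F(\RR)$. In \S\ref{sec:straightening} and \S\ref{sec:diagonal}, we assume that the points of $\PP^1(\RR)$ at which $E_0$ is definite form a single non-empty open arc.

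Choose the coordinate $t$ so that this arc contains $\infty$, and trivialise $\OO(1)$ over $\Aff^1$. As $\OO(1)$ has odd degree, the form $W=W_\RR$ has opposite signs near $+\infty$ and $-\infty$. We may assume that it is positive definite near $+\infty$. Let $p_1<\cdots<p_s$ be the real points of $Z$. For any other real $t$, let $\nu(t)$ be the number of negative eigenvalues of $E_0$ at $t$. The function $\nu$ jumps by $\pm1$ at each $p_i$, and
\begin{equation}\label{eqn:nu}
\nu=\rho\ \text{ on }(-\infty,p_1),\qquad 0<\nu<\rho\ \text{ on }(p_1,p_s),\qquad \nu=0\ \text{ on }(p_s,\infty).
\end{equation}
It need not be monotone. We shall nevertheless realise $W$ as the pull-back of a linear pencil with monotone signature. Choose real numbers
\[
p_1=a_1<a_2<\cdots<a_\rho=p_s.
\]

\begin{lemma}\label{lem:phi}
There exists $\varphi\in\RR(t)$, with no poles in $\RR$ and with $\varphi(p_1)=a_1$, which has the following properties.
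\begin{enumerate}
\item The form $W$ is similar over $\RR(t)$ to $q'=\langle\varphi-a_1,\ldots,\varphi-a_\rho\rangle$.
\item For all real $t\notin[p_1,p_s]$ and all real $u\neq t$, we have
\[
\frac{\varphi(t)-\varphi(u)}{t-u}>0.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Since $\nu$ moves in steps of $\pm1$, there is a $C^\infty$ function $\varphi_0:\RR\to\RR$ which equals $t$ outside $(p_1,p_s)$ and satisfies the following conditions.
\begin{itemize}
\item The inverse image of $\{a_1,\ldots,a_\rho\}$ is $\{p_1,\ldots,p_s\}$.
\item The derivative is non-zero at each $p_i$.
\item For every other $t$, the number of $l$ with $a_l>\varphi_0(t)$ equals $\nu(t)$.
\end{itemize}
The function $\psi_0=\varphi_0-t$ is $C^\infty$ on the circle $\PP^1(\RR)$. By the Weierstrass approximation theorem and Lagrange interpolation, it is a $C^1$-limit of rational functions $\psi$ which are regular on $\PP^1(\RR)$ and satisfy $\psi(p_i)=\psi_0(p_i)$ for all $i$. Take $\varphi=t+\psi$. If $\psi$ is close enough to $\psi_0$, then $\varphi$ also satisfies the three conditions above, and $\varphi'>0$ outside $(p_1,p_s)$.

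Thus $\varphi$ maps each of $(-\infty,p_1)$ and $(p_s,\infty)$ increasingly onto itself. By \eqref{eqn:nu}, it maps $[p_1,p_s]$ into itself. This gives (2).

For (1), the forms $W$ and $q'$ have the same signature at almost all real points. So $d=\det W\cdot\det q'$ is positive at almost all real points. As $\rho$ is odd, $W$ and $dq'$ have the same rank, determinant and signatures. They are isometric by (B).
\end{proof}

\subsection{Decomposing the diagonal}\label{sec:diagonal}
The next argument rests on the positivity of a difference quotient. Colliot-Th\'el\`ene and Pirutka \cite{CTP24} used such a quotient to study zero-cycles on the threefolds $x^2+y^2+z^2=u\,p(u)$.

\begin{lemma}\label{lem:diagonal}
The variety $Y$ is universally $\CH_0$-trivial.
\end{lemma}
\begin{proof}
Consider the function
\[
g=\frac{t-u}{\varphi(t)-\varphi(u)}\cdot\frac{\varphi(t)-a_1}{t-p_1}\ \in\RR(t,u)^*.
\]
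By Lemma \ref{lem:phi}(2), it is positive wherever $t\notin[p_1,p_s]$ and $u\neq t$. We first show that $g$ is a ratio of two values of $q'$ over $\RR(t,u)$.

The subform
\[
q_3=\langle\varphi(t)-a_1,\ \varphi(t)-a_2,\ \varphi(t)-a_\rho\rangle
\]
is definite exactly when $t\notin[p_1,p_s]$. It is similar to a subform of a $2$-fold Pfister form $\omega$, which has signature zero wherever $q_3$ is indefinite. So $\omega\otimes\langle1,-g\rangle$ has signature zero on a dense open subset of $\RR^2$, and is hyperbolic by (B). A six-dimensional subform of an eight-dimensional hyperbolic form is isotropic. Hence $q_3\perp-gq_3$ is isotropic. Since $q_3$ is anisotropic, $g$ is a ratio of two of its values.

Now let $L=\RR(Y)$, let $\eta\in Y(L)$ be the generic point, and identify $u$ with $\pi(\eta)\in L$. By Lemma \ref{lem:phi}(1), there is a non-zero vector $x\in L^\rho$ with
\[
\sum_l(\varphi(u)-a_l)x_l^2=0.
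\]
The field $L$ is formally real, because $Y$ is smooth and has a real point. So $\kappa=\sum_lx_l^2$ is non-zero. Over $L(t)$ we have
\[
q'(x)=\kappa\,(\varphi(t)-\varphi(u)),\qquad q'(1,0,\ldots,0)=\varphi(t)-a_1.
\]
It follows that
\[
\kappa\cdot\frac{t-u}{t-p_1}=g\cdot\frac{q'(x)}{q'(1,0,\ldots,0)}.
\]
The right-hand side is a product of ratios of values of $q'$, and hence of ratios of values of $W_L$. Taking divisors on $\PP^1_L$, we find that $[u]=[p_1]$ in $C(L)$.

Let $y\in Y(\RR)$ be the vertex of the fibre over $p_1$. We have shown that $\theta(\eta-y)=0$. By Lemma \ref{lem:CTS}, the points $\eta$ and $y$ are rationally equivalent on $Y_L$, as required.
\end{proof}

\subsection{Proof of Theorem \ref{thm:real}}
Suppose that $F$ is retract rational. By Theorem \ref{thm:criterion}, it has a real point and $A_0(F)=0$. So $F(\RR)$ is connected by (A).

Conversely, suppose that $F(\RR)$ is non-empty and connected, and choose $\Lambda_0\in F(\RR)$. We have $A_0(F)/2=0$ by (A). The group $C(\RR)$ is killed by $2$, so it vanishes by Lemma \ref{lem:correspondence}. Thus $A_0(Y)=0$ by Lemma \ref{lem:CTS}. As $Z$ has odd degree, $Y$ has a real point, and (A) now shows that $Y(\RR)$ is connected.

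The points at which $E_0$ is definite form the complement of $\pi(Y(\RR))$ in the circle $\PP^1(\RR)$. This set is therefore either empty or a single open arc. In the first case $W$ is isotropic, by Witt's theorem that a totally indefinite form of rank at least three over $\RR(t)$ has a non-trivial zero. Then $Y$ is rational. In the second case Lemma \ref{lem:diagonal} applies. In both cases $Y$ is universally $\CH_0$-trivial, so $F$ is retract rational by Theorem \ref{thm:criterion}. \qed

\section{Counterexamples over the Puiseux series}\label{sec:Puiseux}
We now apply the specialisation method of Voisin \cite{Voi15} and of Colliot-Th\'el\`ene and Pirutka \cite{CTP16}, in the form given by Schreieder \cite{Sch19}. Its use over $\Pui$ is the idea of \cite{CTPS25}.

\subsection{The family}
Suppose that $n\geq5$ and that $n-2$ is not a power of $2$. Write
\[
n-2=a+b,\qquad a=2^e,\qquad 1\leq b<a.
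\]
Let $X_\eps\subset\PP^n$ be given by
\begin{equation}\label{eqn:family}
\sum_{i=1}^ax_i^2+\eps\sum_{j=0}^bjy_j^2=z^2-2w^2,\qquad
\eps\sum_{i=1}^aix_i^2+\sum_{j=0}^by_j^2=z^2-w^2.
\end{equation}
For $n=8$ this is the family of \S\ref{sec:application}. Adding $t$ times the second equation to the first gives a singular quadric exactly when $t$ is one of
\[
-1/(i\eps),\qquad -j\eps,\qquad -1,\qquad -2.
\]
These $n+1$ numbers are distinct when $\eps$ is small and non-zero, so $X_\eps$ is then smooth.

The singular locus of $X_0$ is the union of the two quadrics
\begin{equation}\label{eqn:singular}
\Bigl\{y=z=w=0,\ \sum x_i^2=0\Bigr\},\qquad\Bigl\{x=z=w=0,\ \sum y_j^2=0\Bigr\}.
\end{equation}
It has codimension at least two, so $X_0$ is geometrically integral. It also has no real points. On $X_0(\RR)$ we may take $z=1$. Then $(x,w)$ lies on an ellipsoid, and $y$ lies on a sphere whose squared radius is $1-w^2\geq1/2$. Hence $X_0(\RR)\cong S^a\times S^b$. By Ehresmann's theorem,
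\begin{equation}\label{eqn:topology}
X_\eps(\RR)\cong S^a\times S^b\qquad\text{for all small real }\eps.
\end{equation}

\subsection{An unramified class}
We use Galois cohomology with coefficients in $\ZZ/2$. Let $L=\RR(X_0)$ and put
\[
f=\frac{z+w}{z+\sqrt2\,w},\qquad\beta=(-1)^e\cup(f)\in\HH^{e+1}(L),
\]
where $(-1)^e$ is the $e$-th cup power of the class of $-1$. Recall that $(-1)^e$ vanishes in any field in which the sum of $a$ squares is isotropic.

\begin{lemma}\label{lem:beta}
The class $\beta$ is unramified over $\RR$ and non-zero. It vanishes at every real point of $X_0$.
\end{lemma}
\begin{proof}
Let $v$ be a discrete valuation of $L$ which is trivial on $\RR$. The residue of $\beta$ is $v(f)\cdot(-1)^e$, so we may assume that the sum of $a$ squares is anisotropic over the residue field. Then every non-zero sum of at most $a$ squares in $L$ has even valuation. Scale the coordinates so that $\min\{v(z),v(w)\}=0$. As $b+1\leq a$, both $z^2-w^2$ and $z^2-2w^2$ have even valuation. But at most one of the four factors $z\pm w$, $z\pm\sqrt2\,w$ has positive valuation. So all four have even valuation, and $\beta$ is unramified.

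At a real point of $X_0$ we have $z^2\geq2w^2$, so $f>0$ on a dense subset of $X_0(\RR)$. Since evaluation is locally constant, $\beta$ vanishes on $X_0(\RR)$.

To see that $\beta\neq0$, we specialise to the generic point of the subvariety $y_1=\cdots=y_b=0$. This is a smooth point of $X_0$ at which $f$ is a unit. Put $s=z/w$, and let $K$ be the function field of the conic $y^2=s^2-1$. The residue field in question is the function field of the quadric
\[
x_1^2+\cdots+x_a^2=s^2-2
\]
over $K$. This is a Pfister neighbour attached to the symbol $\alpha=(-1)^e\cup(s^2-2)$. By \cite[Thm.~2.1]{OVV07}, the only elements of $\HH^{e+1}(K)$ which vanish in its function field are $0$ and $\alpha$. The specialisation of $\beta$ comes from
\[
\beta_K=(-1)^e\cup\Bigl(\frac{s+1}{s+\sqrt2}\Bigr)\in\HH^{e+1}(K).
\]
This class is non-zero at the real points of the conic with $-\sqrt2<s<-1$. It differs from $\alpha$ at those with $1<s<\sqrt2$. So $\beta_K\notin\{0,\alpha\}$.
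\end{proof}

\subsection{Proof of Theorem \ref{thm:Puiseux}}
Let $X$ be the variety \eqref{eqn:family} over $\Pui$, with $\eps$ now the variable. It is smooth. By \eqref{eqn:topology} and semi-algebraic triviality \cite[\S9.3]{BCR98}, the set $X(\Pui)$ is non-empty and semi-algebraically connected.

Suppose that $X$ is universally $\CH_0$-trivial. Choose $x\in X_0(\RR)$ and lift it to $X(\Pui)$ by Hensel's lemma. The generic point of $X$ is rationally equivalent to this lift, and the equivalence is defined over some $\RR((\eps^{1/N}))$. By specialisation, the generic point $\eta$ of $X_0$ is rationally equivalent to $x$ on $(X_0)_L$ (see the proof of \cite[Thm.~1.12]{CTP16}).

Let $\widetilde X\to X_0$ be a resolution of singularities which is an isomorphism over the smooth locus. The localisation sequence gives
\begin{equation}\label{eqn:decomposition}
\eta=x+\zeta\quad\text{in }\CH_0(\widetilde X_L),
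\end{equation}
where $\zeta$ is supported over the singular locus of $X_0$.

Let $\xi$ be any scheme point of $\widetilde X$ over this locus. By \eqref{eqn:singular}, the sum of $a$ squares is isotropic over its residue field, and hence over the henselian local ring at $\xi$. Thus $(-1)^e$, and so also $\beta$, vanishes in the fraction field of this ring. It follows that the unramified class $\beta$ takes the value zero at $\xi$.

Finally we pair \eqref{eqn:decomposition} with $\beta$, using the pairing between zero-cycles and unramified cohomology \cite{Mer08}. The left-hand side gives $\beta\in\HH^{e+1}(L)$ and the right-hand side gives $0$. This contradicts Lemma \ref{lem:beta}. \qed

\subsection{Proof of Corollary \ref{cor:unbounded}}
The first assertion follows from \eqref{eqn:topology} and Theorem \ref{thm:real}. For fixed $d$, the existence of a retraction of $X_\eps$ of complexity at most $d$ is a first-order condition on $\eps$ in the language of ordered fields. By the Tarski--Seidenberg theorem, it defines a semi-algebraic subset of $\RR$. If this set had arbitrarily small positive elements, it would contain an interval $(0,\eps_0)$. The condition would then hold for the infinitesimal $\eps\in\Pui$. But we have just shown that this member of the family is not retract rational. \qed

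\end{document}
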